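\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{thmthree}{Theorem \ref{thm:three}}
\newtheorem*{thmfour}{Theorem \ref{thm:four}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\EE}{\mathbf E}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Rational Solutions in Three and Four Unknowns:\\ Hardness and Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a polynomial with integer coefficients, one can ask whether it has a
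rational zero. This problem was recently shown to be undecidable, and 27
unknowns suffice. In this paper we show that it is intractable already with
three unknowns: deciding whether $x^2-5y^2=f(t)$ has a rational solution is
NP-hard under randomized reductions. To our knowledge this is the first
NP-hardness result for rational points on surfaces. With four unknowns,
neither randomness nor large degree is needed. We give an explicit sextic
equation with three integer parameters whose rational solvability is
NP-complete, a counterpart over $\Q$ of the theorem of Manders and Adleman.
Both results are unconditional.
\end{abstract}

\section{Introduction}

For a positive integer $n$, let $\mathrm{HTP}_n(\Q)$ be the problem of
deciding whether a polynomial in $\Z[x_1,\dots,x_n]$ has a zero in $\Q^n$.
Polynomials are given in the dense representation, with coefficients in binary.

A few cases are classical. The problem $\mathrm{HTP}_1(\Q)$ is in P, since
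polynomials over $\Q$ can be factored in polynomial time \cite{LLL}. Quadratic
equations are governed by the Hasse--Minkowski theorem. For two unknowns, as
far as we know, even decidability is open.

At the other end, OpenAI \cite{OAI} proved in 2026 that the problem is
undecidable when $n$ is part of the input. Bhargava and Burungale \cite{BB}
give a Diophantine definition of $\Z$ in $\Q$, from which undecidability
follows for quartics in some fixed number of unknowns. The best explicit
bounds that we know are due to Sun: $\mathrm{HTP}_{27}(\Q)$ is undecidable
\cite{Sun27}, and $\Z$ is Diophantine over $\Q$ with 26 unknowns \cite{Sun26}.

These results say nothing about surfaces and threefolds, where much of the
arithmetic theory of rational points lies. The basic surfaces are the conic
bundles $x^2-ay^2=f(t)$. Under Schinzel's hypothesis, the Brauer--Manin
obstruction decides whether they have rational points \cite{CS}, and Kresch
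and Tschinkel \cite{KT} showed that this obstruction is computable. It remains
to ask whether the decision can be made efficiently.

Over the natural numbers, Manders and Adleman \cite{MA} proved that the
solvability of $ax^2+by=c$ is NP-complete. Their proof depends on integrality
and positivity, and over $\Q$ their equation is trivial. One can transfer it
through a definition of $\Z$ in $\Q$, but only at the cost of dozens of
unknowns. We know of no earlier NP-hardness result over $\Q$ with fewer
unknowns than the undecidability theorems require. In this paper we bring the
number down to three.

\subsection{Our results}

Our main result concerns conic bundle surfaces.

\begin{thmthree}
Given $f\in\Z[t]$, it is NP-hard under randomized reductions to decide whether
\[ x^2-5y^2=f(t) \]
has a rational solution. In particular, $\mathrm{HTP}_3(\Q)$ is not in BPP
unless $\mathrm{NP}=\mathrm{RP}$.
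\end{thmthree}

The reduction has one-sided error: a negative instance always produces an
equation with no solution.

The idea is to let the single unknown $t$ carry a Boolean vector. We take $f$
to be a constant times a product of norms $\Nm_{k_e/\Q}(B_et-A_e)$. The
Boolean values are the Hilbert symbols of these factors with $5$ at certain
chosen primes, and quadratic reciprocity ties them together. Over prime
fields, Cheng, Hill and Wan \cite{CHW} stored Boolean vectors in the quadratic
characters of translates of one unknown. The use of reciprocity to exclude
points on a conic bundle goes back to Iskovskikh \cite{Isk}.

The difficulty is to produce a rational point from a satisfying assignment
without Schinzel's hypothesis. Averaging over $f$ can replace that hypothesis,
as Skorobogatov and Sofos \cite{SS} and Frei and Sofos \cite{FS} have shown in
fixed degree. But random factors have common roots modulo primes that we do
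not control, and such primes would destroy the encoding. We therefore choose
the fields $k_e$ so that each uncontrolled prime can affect at most one
factor, whatever $A_e$ and $B_e$ are. Related conditions on families of fields
occur in the study of multinorm equations \cite{BLP}. We may then choose
$A_e,B_e$ at random, and a second moment estimate, uniform in the degree,
gives the point.

With one more unknown we can fix the equation. Put $h(t)=4t^3-4t+1$.

\begin{thmfour}
Given an odd positive integer $D$ and integers $a\ne0$ and $b$, it is
NP-complete to decide whether
\[ \bigl(5x^2+Dy^2-5Dz^2-D-h(t)-(at+b)^2\bigr)^2=4(at+b)^2h(t) \]
has a solution $(x,y,z,t)\in\Q^4$.
\end{thmfour}

Here the reduction is deterministic. The threefold is birational to a quadric
bundle over an elliptic curve of rank one, and an assignment is stored in the
residues of an integer $n$, where $nP$ is the point on the curve. Such bundles
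were studied for other purposes in \cite{CPS,BN}. We use Robinson's method of
imposing congruences by a ternary quadratic form \cite{Rob}. Primitive divisors
at indices that are products of two primes appear in work of Poonen
\cite{Poo}. The use of periodicity to find inert primitive divisors of odd
multiplicity is due to Cornelissen and Zahidi \cite{CZ}.

Neither theorem depends on the undecidability results above. We prove
Theorem~\ref{thm:four} first, since it is shorter.

\section{Background}

\subsection{The one-in-three satisfiability problem}

An instance of \textsc{1-in-3 SAT} consists of variables and of clauses, each
clause being an ordered triple of distinct variables. A solution is a truth
assignment under which every clause has exactly one true variable. Deciding
whether there is a solution is NP-complete \cite{Sch}, \cite[LO4]{GJ}.

We assume that there is at least one clause, and we list every clause twice.
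Then the number of clauses is even, and each variable lies in an even number of
clauses. By adding an unused variable if necessary, we also make the number of
variables even. An \emph{incidence} is a pair $e=(C,v)$ where $v$ is a variable
of the clause $C$. We write $j_e\in\{1,2,3\}$ for the position of $v$ in $C$.
The number of incidences is even.

\subsection{Norms and quadratic forms}

We use the standard theory of Hilbert symbols and quadratic forms
\cite[Chapters III and IV]{Serre}. Call a prime $p$ \emph{inert} if
$p\equiv\pm2\pmod5$. For $r\in\Q^*$ we have $(5,r)_p=(-1)^{v_p(r)}$ when $p$ is
inert, and the symbol is trivial at every other place except possibly $5$. The
product formula gives
\begin{equation}\label{eq:recip}
 (5,r)_5=\prod_{p\text{ inert}}(-1)^{v_p(r)}.
\end{equation}
Hence $r$ has the form $x^2-5y^2$ with $x,y\in\Q$ if and only if $v_p(r)$ is
even for every inert $p$.

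For an odd positive integer $D$, put
\[ F_D=5x^2+Dy^2-5Dz^2,\qquad S(D)=\{p:(5,D)_p=-1\}. \]
The primes in $S(D)$ are odd and divide $5D$.

\begin{lemma}\label{lem:form}
The form $F_D$ represents $r\in\Q^*$ if and only if $r$ is a nonsquare in
$\Q_p$ for every $p\in S(D)$. Moreover, $v_p(g^2+D)\le v_p(D)$ for all
$p\in S(D)$ and $g\in\Z_p$.
\end{lemma}

\begin{proof}
The quaternary form $F_D-rw^2$ is indefinite, and its discriminant is $r$
modulo squares. So it is isotropic over $\Q_p$ if $r$ is a nonsquare there. If
$r$ is a square in $\Q_p$, it is equivalent to the negative of the norm form of
the quaternion algebra $(5,D)$, and is anisotropic exactly when $p\in S(D)$.
The first claim follows from the Hasse--Minkowski theorem.

Since $-1=2^2-5$, we have $(5,-D)_p=-1$ for $p\in S(D)$, so $-D$ is not a
square in $\Q_p$. If $v_p(g^2+D)>v_p(D)$, it would be one by Hensel's lemma.
\end{proof}

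\section{Complexity of a sextic in four unknowns}

\subsection{An elliptic curve of rank one}

Let $E$ be the curve $w^2+w=t^3-t$, and put $Y=2w+1$, so that $Y^2=h(t)$. The
group $E(\Q)$ is infinite cyclic, generated by the point $P$ with $t=w=0$
\cite[curve 37A1]{Cre}. The smooth locus of this Weierstrass model is a group
scheme over $\Z$, and $P$ is nonsingular modulo every prime. Thus reduction
modulo any positive integer $m$ is a homomorphism from $E(\Q)$ to a group with
at most $m^3$ elements.

Let $W_n$ be the value at $P$ of the $n$th division polynomial
\cite[Exercise 3.7]{Sil}. Then $W_{-n}=-W_n$,
\[ W_1,\dots,W_9=1,\ 1,\ -1,\ 1,\ 2,\ -1,\ -3,\ -5,\ 7, \]
and
\begin{gather}
 W_{m+n}W_{m-n}=W_{m+1}W_{m-1}W_n^2-W_{n+1}W_{n-1}W_m^2,\label{eq:eds}\\
 t(nP)=-W_{n-1}W_{n+1}/W_n^2,\qquad Y(nP)=W_{2n}/W_n^4.\label{eq:coords}
\end{gather}
The integer $W_n$ has $O(n^2)$ digits. The usual doubling formulas, which are
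special cases of (\ref{eq:eds}), divide only by $W_2=1$. They compute $W_n$
modulo $m$ in time polynomial in $\log n$ and $\log m$.

Because $P$ is nonsingular modulo every prime, the fraction for $t(nP)$ is in
lowest terms \cite{Ayad}. Therefore $nP\equiv O\pmod m$ if and only if
$m\mid W_n$. In particular, $P$ has order $5,7,8,9$ modulo $2,3,5,7$
respectively. Finally, the formal group \cite[IV.2 and VII.2]{Sil} shows that
\begin{equation}\label{eq:formal}
 v_p(W_{kn})=v_p(W_n)\qquad\text{if } p\mid W_n \text{ and } p\nmid k.
\end{equation}

\begin{proposition}\label{prop:primitive}
Let $\ell,\ell'$ be distinct primes congruent to $19$ modulo $80$. Let
$D(\ell,\ell')$ be the largest divisor of $W_{\ell\ell'}$ that is coprime to
$W_\ell W_{\ell'}$. Then $P$ has order $\ell\ell'$ modulo each prime factor of
$D(\ell,\ell')$, and
\[ \leg{D(\ell,\ell')}{5}=-1. \]
\end{proposition}

\begin{proof}
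The order divides $\ell\ell'$ and divides neither $\ell$ nor $\ell'$, which
proves the first claim.

For odd $m$ we have $5\nmid W_m$. Taking $n=8$ in (\ref{eq:eds}) gives
\[ W_{m+8}W_{m-8}\equiv 21W_m^2\equiv W_m^2\pmod5 . \]
So for odd $m$ the symbol $\leg{W_m}{5}$ depends only on $m$ modulo $16$. The
numbers $W_\ell$ and $W_{\ell'}$ are coprime, and (\ref{eq:formal}) gives
\[ W_{\ell\ell'}=\pm\,\ell^{i}\ell'^{\,i'}\,W_\ell W_{\ell'}\,D(\ell,\ell') \]
for some integers $i,i'$. Now $-1$, $\ell$ and $\ell'$ are squares modulo $5$,
and $\ell\equiv\ell'\equiv3\pmod{16}$. The required symbol is therefore
$\leg{W_9W_3^2}{5}=\leg75=-1$.
\end{proof}

Write $L(t)=at+b$. The equation of Theorem~\ref{thm:four} is
\begin{equation}\label{eq:sextic}
 \bigl(F_D(x,y,z)-D-h(t)-L(t)^2\bigr)^2=4L(t)^2h(t).
\end{equation}
For a point $Q\ne O$ of $E(\Q)$, put $g(Q)=Y(Q)-L(t(Q))$.

\begin{lemma}\label{lem:cases}
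Equation (\ref{eq:sextic}) has a rational solution if and only if one of the
following holds.
\begin{enumerate}
\item[(i)] There is a point $Q\ne O$ in $E(\Q)$ such that $g(Q)^2+D$ is a
nonsquare in $\Q_p$ for every $p\in S(D)$.
\item[(ii)] The form $F_D$ takes the value $D+h(-b/a)$ at a rational point.
\end{enumerate}
A point $Q$ as in (i) is $p$-integral for every $p\in S(D)$.
\end{lemma}

\begin{proof}
The solutions with $L(t)=0$ give case (ii). For a solution with $L(t)\ne0$,
put $Y=(D+h+L^2-F_D)/(2L)$. Then $Y^2=h(t)$ and $F_D=(Y-L)^2+D$. Conversely,
these two equations imply (\ref{eq:sextic}). Now apply Lemma~\ref{lem:form}.

If $p$ is odd and $Q$ is not $p$-integral, then $v_p(Y)<v_p(t)<0$. Hence
$v_p(g(Q))<0$, and $g(Q)^2+D$ is a square in $\Q_p$.
\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:four}
Given an odd positive integer $D$ and integers $a\ne0$ and $b$, it is
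NP-complete to decide whether equation (\ref{eq:sextic}) has a rational
solution.
\end{theorem}

\begin{proof}
We first show membership in NP. The certificate contains the factorization of
$D$, which determines $S(D)$. Case (ii) can then be tested by
Lemma~\ref{lem:form}. For case (i), put
$m=\prod_{p\in S(D)}p^{v_p(D)+1}$. By the second claim of
Lemma~\ref{lem:form}, the condition in (i) depends only on $Q$ modulo $m$. So
we may take $Q=nP$ with $1\le n\le m^3$. Given $n$, the verifier checks that
$W_n$ is coprime to $m$, computes $g(nP)$ modulo $m$ by (\ref{eq:coords}), and
reads off the square classes.

For hardness, take an instance of \textsc{1-in-3 SAT}. Attach distinct primes
$\ell_C,\ell_v\equiv19\pmod{80}$, of polynomial size, to its clauses and
variables. Put $(\lambda_1,\lambda_2,\lambda_3)=(1,2,-3)$. For each incidence
$e=(C,v)$, let $D_e=D(\ell_C,\ell_v)$, and choose integers
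$n_{e,1},n_{e,2},n_{e,3}$ with sum zero and absolute value at most
$2\ell_C\ell_v$ such that
\[ n_{e,j}\equiv\lambda_j\pmod{\ell_C},\qquad
   n_{e,j}\equiv\begin{cases}-2&\text{if }j=j_e\\ 1&\text{if }j\ne j_e\end{cases}
   \pmod{\ell_v}. \]
This is possible because both triples of residues sum to zero.

Let $p$ be a prime factor of $D_e$. Modulo $p$, the three points $n_{e,j}P$ are
nonzero, and no two are equal or opposite, as one sees from the residues modulo
$\ell_C$. So they are $p$-integral, and their $t$-coordinates $t_j$ are distinct
modulo $p$. Their sum is $O$, so they lie on a line $Y=L_e(t)$, whose
coefficients are $p$-integral. We have $h-L_e^2=4\prod_j(t-t_j)$, and $p$ is
odd. Consequently, if $nP$ is $p$-integral and lies on this line modulo $p$,
then
\begin{equation}\label{eq:three}
 n\equiv n_{e,j}\pmod{\ell_C\ell_v}\quad\text{for some }j.
\end{equation}

By Proposition~\ref{prop:primitive}, the numbers $D_e$ are coprime to each
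other and to $210$. Put $D=21\prod_eD_e$, and choose $L=at+b$ with coefficients
in $[0,D)$ such that
\[ L\equiv t+1\pmod{21},\qquad L\equiv L_e\pmod{D_e}\quad\text{for all }e. \]
All this takes deterministic polynomial time, and no factoring is needed.
There is an even number of incidences, so $\leg D5=1$. Hence $S(D)$ consists of
the inert primes that divide $D$ to an odd power. It contains $3$, and by
Proposition~\ref{prop:primitive} it contains a prime factor of each $D_e$.

Suppose that (\ref{eq:sextic}) has a rational solution. The number $-b/a$ is
$3$-integral, so $D+h(-b/a)\equiv1\pmod3$, which excludes case (ii). Let $Q=nP$
be as in case (i). For each $e$, take $p\in S(D)$ dividing $D_e$. Then $Q$ is
$p$-integral, and $g(Q)\equiv0\pmod p$, since otherwise $g(Q)^2+D$ would be a
square. Thus (\ref{eq:three}) holds. The index $j$ there is determined by $n$
modulo $\ell_C$, so we may call it $j(C)$. Declare $v$ true when
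$n\equiv-2\pmod{\ell_v}$. Then in each clause $C$, exactly the variable in
position $j(C)$ is true.

Conversely, take a solution of the instance, and let $j(C)$ be the position of
the true variable of $C$. Choose $n$ with $n\equiv1\pmod{63}$, with
$n\equiv\lambda_{j(C)}\pmod{\ell_C}$ for every $C$, and with $n\equiv-2$ or
$1\pmod{\ell_v}$ according as $v$ is true or false. Then
\[ nP\equiv P\pmod{21},\qquad nP\equiv n_{e,j(C)}P\pmod{D_e}
   \quad\text{for all }e=(C,v). \]
Since $P$ lies on the line $Y=t+1$, it follows that $g(nP)\equiv0\pmod D$. For
$p\in S(D)$, the valuation of $g(nP)^2+D$ is therefore $v_p(D)$, which is odd.
So case (i) holds.
\end{proof}

\section{Hardness of solving equations in three unknowns}\label{sec:three}

Fix an instance of \textsc{1-in-3 SAT}, and number its incidences
$e=1,\dots,n$. Let $N\ge16$ be the least power of two that is at least $2n$ and
at least the total number of clauses and variables.

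\subsection{A family of number fields}

Attach to the clauses and variables distinct primes $p_C,p_v$ that are
congruent to $1$ modulo $N$ and to $2$ modulo $5$. To make them distinct, take
them from different classes $1+iN$ modulo $N^2$. By Linnik's theorem
\cite[Chapter 18]{IK} they can be chosen of size $N^{O(1)}$, and so they can be
found in polynomial time. Put
\[ c=\prod_Cp_C,\qquad d=c\prod_vp_v. \]
Then $d\equiv1\pmod8$. Also $d\equiv\pm1\pmod5$, since $d$ has an even number
of prime factors.

Let $\zeta$ be a primitive $N$th root of unity. For $1\le e\le n$, define
\[ \beta_e^N=5^{2e-1}d,\qquad k_e=\Q(\zeta,\beta_e),\qquad R_e=\Z[\zeta,\beta_e]. \]
Each prime $p\mid d$ splits completely in $\Q(\zeta)$, and the equation for
$\beta_e$ is Eisenstein at each prime above $p$. So $k_e$ is a totally complex
field of degree $\nu=N^2/2$. Every prime $\pp$ of $k_e$ above $p$ has residue
field $\F_p$, and satisfies $v_\pp(\beta_e)=1$ and $v_\pp(p)=N$. Note that
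$k_e$ contains $\sqrt{5d}$.

The \emph{coordinates} of an element of $R_e$ are taken in the basis
$\zeta^i\beta_e^{i'}$ with $0\le i<N/2$ and $0\le i'<N$. Congruences in $R_e$
modulo an integer are coordinatewise. We write $\Nm$ for the norm to $\Q$.

\begin{proposition}\label{prop:fields}
Let $\gamma_e\in k_e^*$ for $1\le e\le n$.
\begin{enumerate}
\item[(a)] For each $e$, the number of inert primes $p$ with
$v_p(\Nm\gamma_e)$ odd is even.
\item[(b)] For each inert prime $p\nmid d$, there is at most one $e$ with
$v_p(\Nm\gamma_e)$ odd.
\end{enumerate}
\end{proposition}

\begin{proof}
The number $\Nm\gamma_e$ is a norm from $\Q(\sqrt{5d})$, and $d$ is a square in
$\Q_5$. So $(5,\Nm\gamma_e)_5=1$, and (a) follows from (\ref{eq:recip}).

For (b), suppose that $v_p(\Nm\gamma_e)$ is odd. Then $k_e$ has a prime above
$p$ of odd residue degree $u$. This rules out $p=2$, since
$5d\equiv5\pmod8$. The field $\F_{p^u}$ thus contains a primitive $N$th root of
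unity. The order of $p$ modulo $N$ divides $u$ and is a power of two, so
$p\equiv1\pmod N$. Hence $\F_p^*/\F_p^{*N}$ is cyclic of order $N$, and the
quadratic nonresidue $5$ generates it.

Now $5^{2e-1}d$ is an $N$th power in $\F_{p^u}^*$. Taking norms shows that its
$u$th power is an $N$th power in $\F_p^*$. As $u$ is odd, $5^{2e-1}d$ is itself
an $N$th power in $\F_p^*$. This determines $2e-1$ modulo $N$, and so it
determines $e$.
\end{proof}

\subsection{The reduction}

For each $p\mid d$, choose $\epsilon_p\in\Z[\zeta]$ congruent to $1$ modulo one
prime above $p$ and to $0$ modulo all the others. Let $\pp_{e,p}$ be the prime
of $k_e$ above the chosen one. For $e=(C,v)$, choose $\theta_e\in R_e$ with
\[ \theta_e\equiv\begin{cases}
 \epsilon_p(j_e+\beta_e)+(1-\epsilon_p)\beta_e^2&\text{if }p=p_C,\\
 \epsilon_p(1+\beta_e)+(1-\epsilon_p)\beta_e^2&\text{if }p=p_v,\\
 \beta_e^2&\text{for the other }p\mid d
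 \end{cases}\pmod p. \]
Let $M'$ be the product of the primes up to $N^4$ that do not divide $d$, and
put $M=dM'$. Let $T=2^{N^{C_0}}$, where $C_0$ is a large absolute constant, to
be fixed in Section~\ref{sec:random}.

The reduction chooses elements $A_e,B_e\in R_e$, independently and uniformly at
random, subject to the following conditions. The coordinates of $A_e$ lie in
$[0,MT^6)$, those of $B_e$ lie in $[0,MT^4)$, and
\[ (A_e,B_e)\equiv(\theta_e,1)\pmod d,\qquad (A_e,B_e)\equiv(-1,0)\pmod{M'}. \]
It outputs
\begin{equation}\label{eq:f}
 f(t)=c\prod_{e=1}^n\Nm\gamma_e(t),\qquad\text{where }\gamma_e(t)=B_et-A_e.
\end{equation}
Each norm is the determinant of a $\nu\times\nu$ matrix over $\Z[t]$, so $f$ is
computed in polynomial time.

\begin{lemma}\label{lem:local}
Let $t\in\Q$ and $e=(C,v)$. Then $\gamma_e(t)\ne0$. For $p\mid d$, the
valuation $v_p(\Nm\gamma_e(t))$ is odd in exactly two cases:
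\[ p=p_C\text{ and }t\equiv j_e\!\!\pmod p,\qquad\text{or}\qquad
   p=p_v\text{ and }t\equiv1\!\!\pmod p. \]
In these cases $\gamma_e(t)$ has valuation $1$ at $\pp_{e,p}$. If $t$ is an
integer coprime to $d$, all its other valuations above $d$ are zero.
\end{lemma}

\begin{proof}
Let $\pp$ lie above $p\mid d$. If $v_p(t)<0$, then
$v_\pp(\gamma_e(t))=Nv_p(t)$, which is even. Otherwise
\[ \gamma_e(t)\equiv t-s-\beta_e^{i}\pmod{\pp^N}, \]
where $(s,i)$ is $(j_e,1)$ at $\pp_{e,p_C}$, is $(1,1)$ at $\pp_{e,p_v}$, and is
$(0,2)$ at every other prime above $d$. The valuation is $i$ if
$t\equiv s\pmod p$, and $0$ if not. All residue degrees above $d$ are one, so
the lemma follows.
\end{proof}

\begin{proposition}\label{prop:sound}
For every outcome of the random choices, if $x^2-5y^2=f(t)$ has a rational
solution, then the instance has a solution.
\end{proposition}

\begin{proof}
We have $f(t)\ne0$ by Lemma~\ref{lem:local}, so $v_p(f(t))$ is even for every
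inert $p$. Suppose that $p$ is inert and $p\nmid d$. By
Proposition~\ref{prop:fields}(b), at most one factor in (\ref{eq:f}) has odd
valuation at $p$, and therefore none has.

At $p_C$ the constant $c$ has valuation one, so some other factor has odd
valuation. By Lemma~\ref{lem:local}, $t\equiv j(C)\pmod{p_C}$ for a unique
$j(C)\in\{1,2,3\}$. Declare $v$ true when $t\equiv1\pmod{p_v}$.

For $e=(C,v)$, the only inert primes at which $\Nm\gamma_e(t)$ can have odd
valuation are now $p_C$ and $p_v$. By Proposition~\ref{prop:fields}(a), this
happens at both or at neither. So $v$ is true if and only if $j_e=j(C)$.
\end{proof}

For the other direction, fix a solution of the instance. Choose $0\le t_0<d$
such that $t_0$ modulo $p_C$ is the position of the true variable of $C$, and
$t_0\equiv1$ or $2\pmod{p_v}$ according as $v$ is true or false. For integers
$t\equiv t_0\pmod d$, the element $\gamma_e(t)$ lies in a class $\xi_e+MR_e$
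that depends neither on $t$ nor on the random choices. Here
$\xi_e\equiv1\pmod{M'}$. For $e=(C,v)$, put
\[ \fs_e=\begin{cases}\pp_{e,p_C}\,\pp_{e,p_v}&\text{if $v$ is true},\\
   (1)&\text{if $v$ is false}.\end{cases} \]
By Lemma~\ref{lem:local}, every element of $\xi_e+MR_e$ has the same valuations
as $\fs_e$ at the primes above $M$. Call $\gamma\in\xi_e+MR_e$ \emph{good} if
$\gamma\fs_e^{-1}$ is the relative norm of an ideal of $k_e(\sqrt5)$.

\begin{lemma}\label{lem:good}
If $t\equiv t_0\pmod d$ and every $\gamma_e(t)$ is good, then $f(t)$ has the
form $x^2-5y^2$ with $x,y\in\Q$.
\end{lemma}

\begin{proof}
Each $\Nm(\gamma_e(t)\fs_e^{-1})$ is the norm of an ideal of $\Q(\sqrt5)$, so it
has even valuation at every inert prime. The remaining factor
$c\prod_e\Nm\fs_e$ is a square. Indeed, each $p_C$ occurs in it twice, and each
variable lies in an even number of clauses.
\end{proof}

\section{Norms in Random Progressions}\label{sec:random}

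We keep the solution fixed, and show that Lemma~\ref{lem:good} is likely to
apply to one of the integers $t=t_0+ds$ with $0\le s<T$.

The letter $\Lambda$ denotes a quantity bounded by $2^{N^{O(1)}}$, with an
absolute implied constant. It may change from line to line, but it never
depends on $T$ or $C_0$. We take $C_0$ large enough that $T$ exceeds each such
quantity that occurs. We write $1\pm\eta$ for a number in $[1-\eta,1+\eta]$.

Until the final proof, fix $e$ and drop it from the notation. Let $\OO$ be the
ring of integers of $k$. The index $I=[\OO:R]$ has only prime factors dividing
$10d$, and these divide $M$. Give $V=k\otimes\R\cong\mathbb C^{\nu/2}$ the
maximum norm $\|\cdot\|$ and Lebesgue measure. The numbers $M$ and $I$, the
discriminant $|\Delta_k|$, and the norms of the basis elements of $R$ are all
at most $\Lambda$. Since $\vol(V/R)\ge2^{-\nu}$, the norm of an element of $V$
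and its largest coordinate agree up to a factor $\Lambda$.

A \emph{grid} of step $m$ and side $\ell$ is a set of elements $\gamma_0+m\omega$,
where $\omega$ runs over the elements of $R$ with coordinates in $[0,\ell)$. We
call it \emph{small} if all its elements have coordinates of absolute value at
most $3MT^6$. Put $R_p=R\otimes\Z_p$, and normalize Haar measure on
$k\otimes\Q_p$ so that $R_p$ has measure one. Let $\tau(\gamma)$ be the number
of ideals of $\OO$ that divide $\gamma$.

\begin{proposition}\label{prop:weight}
There are a function $r:\xi+MR\to\Z_{\ge0}$, a number $\mu\ge1/\Lambda$, and
functions $\rho_p\ge0$ on $R_p$ for $p\nmid M$, with the following properties.
\begin{enumerate}
\item[(a)] If $r(\gamma)>0$, then $\gamma$ is good. Also
$r(\gamma)\le5^{2\nu}\tau(\gamma)$.
\item[(b)] $\int_{R_p}\rho_p^2\le(1+1/p)^\nu$.
\item[(c)] Let $1\le q\le T^2$. Let $\Gamma\subset\xi+MR$ be a small grid of
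step $qM$ and side at least $T^4$, and let $\gamma_0\in\Gamma$. The mean of $r$
on $\Gamma$ is
\[ (1\pm\Lambda/T)\,\mu\,\rho(\gamma_0,q), \]
where $\rho(\gamma_0,q)$ is the product, over the primes $p\mid q$ with
$p\nmid M$, of the mean of $\rho_p$ on $\gamma_0+qR_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=k(\sqrt5)$. The primes of $k$ above $d$ are inert in $K$. The primes
above $5$ split, because $\sqrt{5d}\in k$ and $d$ is a square in $\Q_5$. As $k$
is totally complex, $K/k$ is a quadratic extension unramified at every place.
The ideal $\fs$ is a product of zero or two inert primes, so its Artin symbol
is trivial. By Artin reciprocity \cite[VI.7]{Neu},
\[ \fs=\kappa\,\mathrm N_{K/k}(\fB) \]
for some $\kappa\in k^*$ and some fractional ideal $\fB$ of $K$. The map
$\Phi(w)=\kappa\,\mathrm N_{K/k}(w)$ sends $\fB$ into $\fs$. These objects are
used only in the analysis, and need not be computed.

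Choose a square root of $\kappa$ in $V$. Identify $K\otimes\R$ with $V^2$ by
sending $w=w_1+w_2\sqrt5$ to
\[ (w',w'')=\bigl(\sqrt\kappa\,(w_1+\sqrt5\,w_2),\ \sqrt\kappa\,(w_1-\sqrt5\,w_2)\bigr). \]
Then $\Phi(w)=w'w''$, and $\fB$ becomes a lattice of covolume
$2^{-\nu}|\Delta_K|^{1/2}\Nm\fs\le\Lambda$. By Minkowski's theorem it contains
a vector $w_0\ne0$ of length at most $\Lambda$. It then contains the lattice
$w_0R[\sqrt5]$, which has full rank and a basis of vectors of length at most
$\Lambda$. So the Voronoi cell of $\fB$ has diameter at most $\Lambda$.

Let $\Omega\subset V$ be the set where every complex component has modulus in
$[T^3,2T^3]$. Define
\[ r(\gamma)=\#\{w\in\fB:\ \Phi(w)=\gamma,\ w'\in\Omega\}. \]

\emph{Proof of (a).} If $w$ is counted by $r(\gamma)$, then $w\fB^{-1}$ is an
integral ideal of relative norm $\gamma\fs^{-1}$. So $\gamma$ is good. There are
at most $\tau(\gamma)$ such ideals. Two elements $w$ giving the same ideal
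differ by a unit of relative norm one, all of whose conjugates then have
modulus in $[1/2,2]$. Distinct integers of $K$ are at distance at least $1$ in
the maximum norm. By comparing volumes, there are at most $5^{2\nu}$ such
units.

\emph{Proof of (b).} For any prime $p$, push the Haar probability measure on
$\fB\otimes\Z_p$ forward by $\Phi$. The module $\fB\otimes\Z_p$ is free of rank
one over $\OO_K\otimes\Z_p$. In terms of a generator, $\Phi$ is the relative
norm times a generator of $\fs\otimes\Z_p$. Since $K/k$ is unramified, every
unit of $\OO\otimes\Z_p$ is the norm of a unit. The image measure is therefore
invariant under units. It gives the zero divisors measure zero, so it has a
density $\rho_p$ that depends only on the valuations at the primes above $p$.

If $p\mid M$, then $\rho_p$ is a positive constant on $\xi+MR_p$, because the
valuations there are those of $\fs$. Let $\rho_M$ be the product of these
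constants.

If $p\nmid M$, then $R_p=\OO\otimes\Z_p$, and $\rho_p$ is a product of factors
$\rho_\pp$ over $\pp\mid p$. Put $\eta=1/\Nm\pp$. The elements of valuation $i$
have measure $(1-\eta)\eta^i$, and on them
\[ \rho_\pp=\begin{cases}(i+1)(1-\eta)&\text{if $\pp$ splits in $K$},\\
 1+\eta&\text{if $\pp$ is inert in $K$ and $i$ is even},\\
 0&\text{if $\pp$ is inert in $K$ and $i$ is odd}.\end{cases} \]
Summing the series gives $\int\rho_\pp^2=1+\eta$ for both kinds of prime. There
are at most $\nu$ primes above $p$, which proves (b).

\emph{Proof of (c).} Let $\ell$ be the side of $\Gamma$. We can write
$\Gamma=(\gamma_0+qMR)\cap\Pi$, where $\Pi$ is a half-open coordinate cube in
$V$ of edge $qM\ell$. The condition $\Phi(w)\in\gamma_0+qMR$ depends only on $w$
modulo $qMI\fB$, since $I\OO\subset R$. The proportion of classes that satisfy
it is
\begin{equation}\label{eq:proportion}
 \prod_{p\mid qM}\int_{\gamma_0+qMR_p}\rho_p=(qM)^{-\nu}\rho_M\,\rho(\gamma_0,q).
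\end{equation}
For $q=1$ this is a positive multiple of $(MI)^{-2\nu}$, so $\rho_M\ge1/\Lambda$.

We count the points of each such class in the region
\[ \mathcal R=\{(w',w''):\ w'\in\Omega,\ w'w''\in\Pi\}. \]
Integrating first over $w''$ gives
$\vol\mathcal R=(2\pi\log2)^{\nu/2}\vol\Pi$. On $\mathcal R$, both $\|w'\|$ and
$\|w''\|$ are at most $\Lambda T^3$, because $\Gamma$ is small. The Voronoi cell
of $qMI\fB$ has diameter at most $\Lambda q$. A displacement of this size
changes $w'$ by at most $\Lambda q$, and changes the coordinates of $w'w''$ by
at most $\Lambda qT^3$. Relative to the radius $T^3$ and the edge $qM\ell$
respectively, both changes are at most $\Lambda/T$.

So the union of the cells centred at the points of one class in $\mathcal R$
lies between two regions of the same shape as $\mathcal R$, each of volume
$(1\pm\Lambda/T)\vol\mathcal R$. Summing over the classes and using
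(\ref{eq:proportion}), we get
\[ \sum_{\gamma\in\Gamma}r(\gamma)
 =(1\pm\Lambda/T)\,(qM)^{-\nu}\rho_M\,\rho(\gamma_0,q)\,
 \frac{\vol\mathcal R}{\vol(V^2/\fB)}. \]
Since $\vol\Pi=(qM\ell)^\nu\vol(V/R)$, this proves (c) with
\[ \mu=\rho_M(2\pi\log2)^{\nu/2}\,\frac{\vol(V/R)}{\vol(V^2/\fB)}\ge1/\Lambda.
 \qedhere \]
\end{proof}

For $0\le s<T$, define the random variable $U_s=r(\gamma(t_0+ds))/\mu$.

\begin{proposition}\label{prop:moments}
For $0\le s<s'<T$ we have
\begin{align}
 \EE\,U_s&=1\pm\Lambda/T,\label{eq:first}\\
 \EE\,U_sU_{s'}&\le(1+\Lambda/T)\prod_{p\mid s'-s,\ p>N^4}(1+1/p)^\nu,\label{eq:pair}\\
 \EE\,U_s^2&\le\Lambda(\log T)^{3\nu}.\label{eq:diag}
\end{align}
The first and third estimates hold for every $0\le s<T$.
\end{proposition}

\begin{proof}
Put $t=t_0+ds<dT$. For fixed $B$, the element $\gamma(t)=Bt-A$ is uniform on a
small grid of step $M$ and side $T^6$. So (\ref{eq:first}) is
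Proposition~\ref{prop:weight}(c) with $q=1$.

For (\ref{eq:pair}), put $q=d(s'-s)\le T^2$, so that
$\gamma(t_0+ds')=\gamma(t)+qB$. The coordinates of $\gamma(t)$ always lie in
$(-MT^6,dMT^5)$. Hence $\gamma(t)$ lies in one fixed small grid
$\Gamma^*\subset\xi+MR$ of step $M$. We may take its side to be divisible by $q$
and to lie between $T^6$ and $T^6+2dT^5$. Then
$|\Gamma^*|\le(1+\Lambda/T)T^{6\nu}$. As $r\ge0$, we obtain
\[ \EE\,U_sU_{s'}\le\frac{1+\Lambda/T}{\mu^2|\Gamma^*|}
 \sum_{\gamma\in\Gamma^*}r(\gamma)\,\EE_B\,r(\gamma+qB). \]
Here $qB\in MR$, because $d\mid q$ and $B\in M'R$. The element $\gamma+qB$ is
uniform on a small grid of step $qM$ and side $T^4$, and it is congruent to
$\gamma$ modulo $q$. The inner mean is therefore
$(1\pm\Lambda/T)\mu\rho(\gamma,q)$.

Next split $\Gamma^*$ into $q^\nu$ grids of step $qM$, each of side at least
$T^4$. The function $\rho(\gamma,q)$ is constant on each of them. A second
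application of Proposition~\ref{prop:weight}(c) bounds $\EE\,U_sU_{s'}$ by
$1+\Lambda/T$ times the mean of $\rho(\gamma,q)^2$ over the classes of $\xi+MR$
modulo $qMR$. These classes are equidistributed in the product of the groups
$R_p/qR_p$ with $p\mid q$ and $p\nmid M$. By Cauchy--Schwarz and
Proposition~\ref{prop:weight}(b), the mean is at most the product of
$(1+1/p)^\nu$ over those primes. They all divide $s'-s$ and exceed $N^4$. This
proves (\ref{eq:pair}).

For (\ref{eq:diag}), choose $H$ with $T^6\le H\le\Lambda T^6$ such that
$\|\gamma(t)\|\le H$ always holds. Let $\tau_3(\fa)$ count the ordered
factorizations of an ideal $\fa$ into three ideals. Checking prime powers shows
that $\tau(\gamma)^2\le\sum_{\fa\mid\gamma}\tau_3(\fa)$. Distinct elements of
$\fa$ are at distance at least $(\Nm\fa)^{1/\nu}$. So $\fa$ has at most
$(3H)^\nu/\Nm\fa$ nonzero elements with $\|\gamma\|\le H$, and it has none if
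$\Nm\fa>H^\nu$. With $\delta=1/\log H$ and $\zeta_k$ the Dedekind zeta function,
we get
\begin{align*}
 \sum_{0<\|\gamma\|\le H}\tau(\gamma)^2
 &\le(3H)^\nu\sum_{\Nm\fa\le H^\nu}\frac{\tau_3(\fa)}{\Nm\fa}
 \le(3H)^\nu H^{\nu\delta}\zeta_k(1+\delta)^3\\
 &\le(9H)^\nu(1+\log H)^{3\nu}.
\end{align*}
The element $\gamma(t)$ is nonzero, and takes each value with probability at
most $T^{-6\nu}$. Now (\ref{eq:diag}) follows from
Proposition~\ref{prop:weight}(a) and $\mu\ge1/\Lambda$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:three}
Given $f\in\Z[t]$, it is NP-hard under randomized reductions to decide whether
$x^2-5y^2=f(t)$ has a rational solution. In particular, $\mathrm{HTP}_3(\Q)$ is
not in BPP unless $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}

\begin{proof}
Use the reduction of Section~\ref{sec:three}. If the instance has no solution,
then by Proposition~\ref{prop:sound} the equation has none.

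Suppose that the instance has a solution. Restore the subscript $e$, and put
\[ Z=\sum_{0\le s<T}\ \prod_{e=1}^nU_{e,s}. \]
If $Z>0$, the equation has a rational solution by
Proposition~\ref{prop:weight}(a) and Lemma~\ref{lem:good}. The choices for
different $e$ are independent, so $\EE\,Z=(1\pm\Lambda/T)\,T$.

We have $n\nu\le N^3/4$. Hence $(1+1/p)^{n\nu}\le1+N^3/(2p)$ for $p>N^4$. For
any positive integer $u$, there are at most $T^2/u$ ordered pairs $s\ne s'$
with $u\mid s-s'$. Expanding the product over primes gives
\[ \sum_{s\ne s'}\ \prod_{p\mid s-s',\ p>N^4}\Bigl(1+\frac{N^3}{2p}\Bigr)
 \le T^2\prod_{p>N^4}\Bigl(1+\frac{N^3}{2p^2}\Bigr)
 \le T^2\exp\Bigl(\frac1{2N}\Bigr). \]
Together with (\ref{eq:pair}) and (\ref{eq:diag}), this yields
\[ \frac{\EE\,Z^2}{(\EE\,Z)^2}\le\exp\Bigl(\frac1{2N}\Bigr)
 +\frac{\Lambda(\log T)^{N^3}}{T}. \]
Recall that $T=2^{N^{C_0}}$, and that $\Lambda$ does not depend on $C_0$. For a
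sufficiently large absolute constant $C_0$, the right side is at most $1+1/N$.
By Chebyshev's inequality, $Z>0$ with probability at least $1-1/N\ge15/16$.

Finally, a BPP algorithm for $\mathrm{HTP}_3(\Q)$ would put NP inside BPP, and
this implies $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\section{Open Problems}

The main question left open is that of two unknowns: is $\mathrm{HTP}_2(\Q)$
NP-hard? Our methods do not seem to reach it. They use varieties that can have
rational points in exponentially many congruence classes, and we know no
supply of curves of genus at least two with this property.

For three unknowns, can the reduction be made deterministic? Randomness is
used only to guarantee a rational point when the instance has a solution. Is
the problem of Theorem~\ref{thm:three} in NP, without Schinzel's hypothesis? Is
there an NP-hard family of surfaces of bounded degree?

For four unknowns, can the degree in Theorem~\ref{thm:four} be lowered from six
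to four? And what is the least $n$ for which $\mathrm{HTP}_n(\Q)$ is
undecidable?

\begin{thebibliography}{99}

\bibitem{Ayad} M. Ayad. Points $S$-entiers des courbes elliptiques.
\emph{Manuscripta Math.} 76 (1992), 305--324.

\bibitem{BLP} E. Bayer-Fluckiger, T.-Y. Lee and R. Parimala. Hasse principles
for multinorm equations. \emph{Adv. Math.} 356 (2019).

\bibitem{BN} J. Berg and M. Nakahara. Rational points on conic bundles over
elliptic curves. arXiv:1906.09646.

\bibitem{BB} M. Bhargava and A. Burungale. A Diophantine definition of $\Z$ in
$\Q$. arXiv:2611.16130.

\bibitem{CHW} Q. Cheng, J. E. Hill and D. Wan. Counting value sets: algorithm
and complexity. arXiv preprint, 2011.

\bibitem{CPS} J.-L. Colliot-Th\'el\`ene, A. P\'al and A. N. Skorobogatov.
Pathologies of the Brauer--Manin obstruction. \emph{Math. Z.} 282 (2016),
799--817.

\bibitem{CS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc. Sur le principe de
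Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel.
\emph{Acta Arith.} 41 (1982), 33--53.

\bibitem{CZ} G. Cornelissen and K. Zahidi. Elliptic divisibility sequences and
undecidable problems about rational points. \emph{J. Reine Angew. Math.} 613
(2007), 1--33.

\bibitem{Cre} J. E. Cremona. \emph{Algorithms for Modular Elliptic Curves}, 2nd
ed. Cambridge University Press, 1997.

\bibitem{FS} C. Frei and E. Sofos. Random conic bundle surfaces satisfy the
Hasse principle. arXiv:2604.07047.

\bibitem{GJ} M. R. Garey and D. S. Johnson. \emph{Computers and
Intractability}. Freeman, 1979.

\bibitem{Isk} V. A. Iskovskikh. A counterexample to the Hasse principle for a
system of two quadratic forms in five variables. \emph{Mat. Zametki} 10 (1971),
253--257.

\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}.
American Mathematical Society, 2004.

\bibitem{KT} A. Kresch and Y. Tschinkel. Effectivity of Brauer--Manin
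obstructions. \emph{Adv. Math.} 218 (2008), 1--27.

\bibitem{LLL} A. K. Lenstra, H. W. Lenstra, Jr. and L. Lov\'asz. Factoring
polynomials with rational coefficients. \emph{Math. Ann.} 261 (1982), 515--534.

\bibitem{MA} K. L. Manders and L. Adleman. NP-complete decision problems for
binary quadratics. \emph{J. Comput. System Sci.} 16 (1978), 168--184.

\bibitem{Neu} J. Neukirch. \emph{Algebraic Number Theory}. Springer, 1999.

\bibitem{OAI} OpenAI. Hilbert's tenth problem over the rational numbers.
Preprint, github.com/openai/math, September 2026.

\bibitem{Poo} B. Poonen. Hilbert's tenth problem and Mazur's conjecture for
large subrings of $\Q$. \emph{J. Amer. Math. Soc.} 16 (2003), 981--990.

\bibitem{Rob} J. Robinson. Definability and decision problems in arithmetic.
\emph{J. Symbolic Logic} 14 (1949), 98--114.

\bibitem{Sch} T. J. Schaefer. The complexity of satisfiability problems. In
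\emph{Proc. 10th STOC} (1978), 216--226.

\bibitem{Serre} J.-P. Serre. \emph{A Course in Arithmetic}. Springer, 1973.

\bibitem{Sil} J. H. Silverman. \emph{The Arithmetic of Elliptic Curves}, 2nd
ed. Springer, 2009.

\bibitem{SS} A. N. Skorobogatov and E. Sofos. Schinzel Hypothesis on average
and rational points. \emph{Invent. Math.} 231 (2023), 673--739.

\bibitem{Sun27} Z.-W. Sun. 27 unknowns for Hilbert's tenth problem over the
rationals. arXiv:2610.20691.

\bibitem{Sun26} Z.-W. Sun. $\Z$ is diophantine over $\Q$ with 26 unknowns.
arXiv:2611.14605.

\end{thebibliography}

\end{document}
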